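\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\di}{\,\mathrm d}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\DeclareMathOperator{\Div}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Energy cascade for long-range wave equations]{Energy cascade in defocusing wave equations with long-range nonlinearity}
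\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the equation $u_{tt}-\Delta u+|u|^{p-1}u=0$ on $\R^d$ for all long-range exponents, that is, for $0<(d-1)(p-1)\le 2$. Near the light cone its normal form is a one-dimensional equation in which the direction of propagation is a parameter. We carry a monotonicity formula of the normal form over to the full equation. We deduce that every nonzero localized solution sends all of its energy to infinite frequency, with no assumption of symmetry or smallness. For the cubic equation the $H^\sigma$ norms, $\sigma>1$, grow at least like $t^{\kappa(\sigma-1)}$ on the line and like $(\log t)^{\kappa(\sigma-1)}$ on the plane, for each $\kappa<1/8$. None of these solutions scatters, even after a phase correction in Fourier space. The threshold for $p$ is sharp.
\end{abstract}

\maketitle
\tableofcontents

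\section{Introduction}

This paper concerns the distribution of energy among the Fourier modes, at large times, for the defocusing wave equation
\begin{equation}\label{NLW}
u_{tt}-\Delta u+|u|^{p-1}u=0,\qquad u=u(t,x)\in\R,\quad x\in\R^d,\quad p>1 .
\end{equation}
We prove that, when the nonlinearity is of long range, the energy of a localized solution leaves every bounded set of frequencies.

\medskip

The question whether a Hamiltonian PDE with coercive energy has smooth solutions with unbounded higher Sobolev norms was put forward by Bourgain \cite{Bou} for the Schr\"odinger equation on the torus. Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} obtained arbitrarily large finite growth. Unbounded orbits were constructed on product spaces in \cite{HPTV}, and recently by Chen for the half-wave equation on the circle and on the line \cite{Ch1,Ch2} and for the cubic Schr\"odinger equation on the square torus \cite{Ch3}. These works produce particular solutions. For the integrable Szeg\H o equation, unbounded orbits are generic in the sense of Baire \cite{GG,GePu}.

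On Euclidean space one usually expects the spectrum to freeze. A free wave has size $t^{-(d-1)/2}$, so the effective potential $|u|^{p-1}$ in \eqref{NLW} should have size $t^{-m}$, where
\begin{equation}\label{defm}
m:=\frac{(d-1)(p-1)}2 .
\end{equation}
In a large part of the short-range case $m>1$, localized solutions are known to approach free waves. For instance, this holds for $d=2$ and $p>2\sqrt5-1$ \cite{WY2}; see also \cite{LS,LSW} and the references there. For the Schr\"odinger and Klein--Gordon equations on the line the spectrum of small solutions freezes even at the borderline long-range exponent, where only the phase has to be corrected \cite{HN,De}.

Much less is known about \eqref{NLW} in the long-range case $m\le1$. This case contains every power on the line, the cubic equation on the plane, and $p\le2$ in three dimensions. For $d=1$, Lindblad and Tao \cite{LT} proved that $\|u(t)\|_{L^\infty}$ tends to zero on average, which excludes scattering to a free wave. Wei and Yang \cite{WY1} obtained a polynomial rate of decay, and pointed out that the asymptotic state is unknown even for small data. Shen \cite{Sh} showed that the energy gathers near the light cone. Pointwise bounds for $d=2,3$ are given in \cite{WY2,WY3}. We know of no earlier rate of growth for a Sobolev norm of a solution of \eqref{NLW}, and for $d\ge2$ of no earlier proof that such a norm can be unbounded in the long-range case.

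Here we decide the question of Sobolev growth, and that of scattering up to a phase, for all $d$ and all long-range $p$. The following points describe the scope of the result.
\begin{enumerate}
\item[i.] The cascade occurs for \emph{every} nonzero datum of finite weighted energy, in particular for every nonzero Schwartz datum.
\item[ii.] It involves \emph{all} of the energy, and the lower bounds hold at \emph{all} large times.
\item[iii.] The frequency reached at time $t$ is at least a power of $t$ if $m<1$, and at least a power of $\log t$ if $m=1$.
\item[iv.] The statement fails as soon as $p$ crosses the threshold $m=1$.
\item[v.] We do not construct an asymptotic profile, and we do not claim that our exponent of growth is optimal.
\end{enumerate}

The plan of the proof comes from the work of Gallone and Pasquali \cite{GP} on anisotropic lattices, which extends \cite{BP}. They show that, in a very weakly transverse regime, the normal form is a one-dimensional PDE for each value of the transverse variable, and they read the energy spectrum of the lattice off the special structure of that PDE. For \eqref{NLW} the anisotropy is created by the evolution, since an outgoing wave occupies a thin shell of radius $t$. The normal form in the shell is the asymptotic equation in the sense of H\"ormander \cite{Ho}; for certain quasilinear equations, asymptotic equations are known to produce growth of derivatives \cite{Al}. In our case the normal form is \eqref{NLW} itself with $d=1$, written in characteristic coordinates and in a slow time. The role played by integrability in \cite{GP} is taken by the multipliers which Wei and Yang \cite{WY1} introduced to prove pointwise decay on the line.

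Two steps are new. The first is the observation that these multipliers confine the energy to a shell which is too thin for the amplitude that they allow: the $L^2$ norm of $u$ in the shell tends to zero, so $u$ must oscillate faster and faster. For $d=1$ the weighted bounds needed for this are essentially those of \cite{WY1}. The second is the passage to $d\ge2$ without symmetry and for infinite times. We do not compare $u$ with a solution of the normal form. We transfer the monotonicity formula instead, and show that each term neglected in the normal form is either integrable in time or of the right sign. The sign of the transverse term has the same origin as in the weighted estimates of Dafermos and Rodnianski \cite{DR}.

\medskip

Section \ref{results} contains the statements. In Section \ref{regime} we derive the normal form and a weighted identity. In Section \ref{dynamics} we choose the weights. In Section \ref{approx} we estimate the errors and prove the theorems. Appendices \ref{appA} and \ref{appB} contain the proofs of two a priori bounds, and Appendix \ref{appC} deals with the short-range case.

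\medskip

\emph{Notation.} We write $q:=p+1$, $r:=|x|$, $\omega:=x/r$, $u_r:=\omega\cdot\nabla u$, $\nabla_\perp u:=\nabla u-u_r\omega$, $\partial u:=(u_t,\nabla u)$ and $\Box:=\partial_t^2-\Delta$. The Fourier projector on $\{|\xi|\le M\}$ is $\Pi_M$. We set $\la g\ra:=\int_{\Sph^{d-1}}g\di\omega$. For $d=1$ the sphere is $\{\pm1\}$ with the counting measure, and angular derivatives are zero. The symbol $\lesssim$ denotes an inequality up to a constant, whose dependence is specified in Section \ref{approx}, and $\simeq$ denotes $\lesssim$ in both directions.

\section{Main Results}\label{results}

The energy density and the energy of \eqref{NLW} are
\[
e:=\frac{u_t^2+|\nabla u|^2}2+\frac{|u|^q}q,\qquad E:=\int_{\R^d}e\di x .
\]
We always have $p(d-2)\le d$, which is automatic if $m\le1$. Then $u\mapsto|u|^{p-1}u$ is Lipschitz from bounded sets of $H^1$ to $L^2$. By the classical theory (see \cite{St}), each datum $(u,u_t)|_{t=0}=(u_0,u_1)\in H^1\times L^2$ gives a unique solution with $(u,u_t)\in C(\R;H^1\times L^2)$. The solution depends continuously on the datum, conserves $E$, and propagates with speed at most one. We call it \emph{localized} if
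\[
\cE:=\int_{\R^d}\big(u_0^2+(1+|x|^2)\,e(0,x)\big)\di x<\infty .
\]
The rates are expressed through the \emph{slow time} and the exponent
\begin{equation}\label{slow}
s(t):=\begin{cases}t^{1-m}/(1-m)&\text{if }m<1,\\ 2+\log t&\text{if }m=1,\end{cases}
\qquad\qquad \kappa_0:=\frac{p-1}{(p+1)^2}.
\end{equation}

\begin{theorem}\label{main}
Let $d\ge1$ and $p>1$ satisfy $m\le1$, and let $0<\kappa<\kappa_0$ and $C_0>0$. There are $\eta=\eta(p,\kappa)>0$ and $C_1=C_1(d,p,\kappa,C_0)$ such that every solution of \eqref{NLW} with $\cE\le C_0$ satisfies
\begin{equation}\label{cascade}
\big\|\Pi_{s(t)^\kappa}\partial u(t)\big\|_{L^2}^2+\Big|\,\|\partial u(t)\|_{L^2}^2-2E\,\Big|\le C_1\,s(t)^{-\eta},\qquad\forall\,t\ge1 .
\end{equation}
In particular, for every nonzero localized solution there is $T$ such that
\begin{equation}\label{growth}
\|\partial u(t)\|_{\dot H^{\sigma-1}}\ge\sqrt E\;s(t)^{\kappa(\sigma-1)},\qquad\forall\,t\ge T,\quad\forall\,\sigma>1 .
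\end{equation}
\end{theorem}

\begin{remark}
The norm in \eqref{growth} may be infinite if the datum or the nonlinearity is not smooth enough. For $p=3$ and $d=1,2$, data in $C_c^\infty$ give smooth solutions with compact support at each time, so all the norms are finite. In this case $\kappa_0=1/8$, and $s(t)$ equals $t$ on the line and $2+\log t$ on the plane.
\end{remark}

Behind Theorem \ref{main} lies the following description in physical space.

\begin{theorem}\label{shell}
Let $d\ge1$ and $p>1$ satisfy $m\le1$, and let $4/q^2<b<1$ and $C_0>0$. There are $\eta=\eta(p,b)>0$ and $C_1=C_1(d,p,b,C_0)$ such that every solution with $\cE\le C_0$ satisfies
\begin{equation}\label{shellest}
\int_{|t-r|\ge s(t)^b}e\di x\le C_1\,s(t)^{-\eta},\qquad
\int_{|t-r|\le s(t)^b}u^2\di x\le C_1\,s(t)^{\,b-2/q},\qquad\forall\,t\ge1 .
\end{equation}
\end{theorem}

Since $q>2$, one can take $4/q^2<b<2/q$, and then both integrals tend to zero. Theorem \ref{main} has two direct consequences.

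\begin{corollary}\label{noscatt}
Let $m\le1$ and let $u$ be a localized solution. Let $\cM(t)$ be any family of matrix-valued Fourier multipliers which is uniformly bounded on $L^2(\R^d)^{1+d}$. Then for every $g\in L^2(\R^d)^{1+d}$
\[
\liminf_{t\to+\infty}\|\partial u(t)-\cM(t)g\|_{L^2}\ge\sqrt{2E}.
\]
Thus no nonzero localized solution is asymptotic in the energy norm to a free wave, or to a free wave whose Fourier transform is corrected by a time-dependent phase.
\end{corollary}

\begin{corollary}\label{baire}
Let $m\le1$, $\sigma>1$ and $0<\kappa<\kappa_0$. For a dense $G_\delta$ set of data in $H^\sigma\times H^{\sigma-1}$ one has
$\limsup_{t\to+\infty}s(t)^{-\kappa(\sigma-1)}\|\partial u(t)\|_{\dot H^{\sigma-1}}=\infty$.
\end{corollary}

The bound $m\le1$ cannot be raised.

\begin{proposition}\label{sharp}
Let $m>1$ and $p(d-2)\le d$, and let $(u_0,u_1)\in H^1\times L^2$ be nonzero and compactly supported. There is $M$ such that, for all small $\epsilon>0$, the solution with datum $\epsilon(u_0,u_1)$ satisfies $\inf_{t\ge0}\|\Pi_M\partial u(t)\|_{L^2}>0$.
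\end{proposition}

\subsection{Further remarks}

\begin{remark}
By time reversal, the same results hold as $t\to-\infty$. The energy of a localized solution therefore comes from infinite frequency and returns there.
\end{remark}

\begin{remark}
For $d=1$ the energy controls $\|u\|_{L^\infty}$, and hence $\||u|^{p-1}u_x\|_{L^2}$. So $\|\partial u(t)\|_{\dot H^1}=O(t)$ for data in $H^2\times H^1$. Together with \eqref{growth}, this places the norm between two positive powers of $t$ for every nonzero localized datum in that space.
\end{remark}

\section{The weakly transverse regime}\label{regime}

\subsection{The normal form equation}

We use the characteristic coordinates
\[
\tau:=\frac{t+r}2,\qquad\theta:=\frac{t-r}2,\qquad\text{so that}\qquad r=\tau-\theta,\quad\partial_\tau=\partial_t+\partial_r,\quad\partial_\theta=\partial_t-\partial_r .
\]
In these coordinates
\begin{equation}\label{defW}
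e=\frac{u_\tau^2+u_\theta^2}4+W,\qquad W:=\frac{|\nabla_\perp u|^2}2+\frac{|u|^q}q .
\end{equation}
For $r>0$, the function $\psi:=r^{(d-1)/2}u$ solves
\begin{equation}\label{eqpsi}
\psi_{\tau\theta}+r^{-m}|\psi|^{p-1}\psi+r^{-2}(\lambda_d-\Delta_\omega)\psi=0,\qquad\lambda_d:=\frac{(d-1)(d-3)}4,
\end{equation}
and its derivatives are
\begin{equation}\label{dpsi}
\psi_\tau=r^{\frac{d-1}2}\Big(u_\tau+\frac{d-1}{2r}u\Big),\qquad
\psi_\theta=r^{\frac{d-1}2}\Big(u_\theta-\frac{d-1}{2r}u\Big).
\end{equation}
Where $|\theta|\ll\tau$, the radius $r$ is close to $\tau$, and the coefficient $r^{-2}$ of the transverse term is much smaller than $r^{-m}$. If one drops that term, replaces $r$ by $\tau$ and writes $\psi=V(s(\tau),\theta,\omega)$, one finds
\begin{equation}\label{NF}
V_{s\theta}+|V|^{p-1}V=0 .
\end{equation}
This is the normal form equation, with $\omega$ as a parameter. The reduction is formal and serves only to select the weights. All our estimates are proved for the exact equation.

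We record the properties of the slow time that we need. For $m\le1$ and $\tau\ge2$, \eqref{slow} gives
\begin{equation}\label{sprop}
\begin{gathered}
s'(\tau)=\tau^{-m},\qquad 1\le s(\tau)\simeq s(2\tau)\lesssim\tau,\\
\tau\le\tau^ms(\tau)\lesssim\tau\log\tau,\qquad(2-m)\,\tau^{m-1}s(\tau)\ge2 .
\end{gathered}
\end{equation}

\subsection{A weighted identity}

In this subsection $u$ has compactly supported data. Multiplier identities, here and in the appendices, hold in the sense of distributions. To justify them, apply the computation to a space-time mollification $u_n$ of $u$. Since $u_n\to u$ in $H^1_{\rm loc}\cap L^{2p}_{\rm loc}$, we have $\Box u_n+|u_n|^{p-1}u_n\to0$ in $L^2_{\rm loc}$, and all the densities converge in $L^1_{\rm loc}$. The densities are continuous in $t$ with values in $L^1_{\rm loc}$, so the identities can be integrated against Lipschitz cutoffs between any two times.

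For example, $e_t=\Div(u_t\nabla u)$ and $e+u_tu_r=\frac12u_\tau^2+W$. Hence, for a locally Lipschitz function $g$,
\begin{equation}\label{flux}
\ddt\int g(\theta)\,e\di x=\frac12\int g'(\theta)\Big(\frac{u_\tau^2}2+W\Big)\di x .
\end{equation}

Define the following functions of $(t,r)$:
\[
U:=\frac{\la|\psi|^q\ra}{q\,r^m},\qquad Y:=\frac{\la|\nabla_\omega\psi|^2+\lambda_d\psi^2\ra}{2r^2},\qquad\cW:=r^{d-1}\la W\ra .
\]
They satisfy
\begin{equation}\label{UY}
U+Y=\cW+\frac{\lambda_d\la\psi^2\ra}{2r^2},\qquad0\le U\le\cW,\qquad Y\ge\frac{\lambda_d\la\psi^2\ra}{2r^2}.
\end{equation}
On any radial region, $\int\cW\di r=\int W\di x$ and $\int\la\psi^2\ra\di r=\int u^2\di x$.

\begin{lemma}\label{identity}
Let $\phi(t,r)$ be a Lipschitz cutoff supported in $\{r>0\}$, and let $A,B,c$ be smooth functions of $(\tau,\theta)$ near its support. Set
\begin{align*}
\cD&:=\tfrac12B\la\psi_\theta^2\ra+A(U+Y)-\tfrac12c_\theta\la\psi^2\ra,&
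N&:=A_\tau+B_\theta-\frac{mA}\tau,\\
\cJ&:=\tfrac12A\la\psi_\tau^2\ra+B(U+Y)+c\la\psi\psi_\tau\ra,&
R&:=\frac1r\Big(\frac{\theta A}\tau-B\Big),\\
\cQ&:=\tfrac12\big\la-A_\theta\psi_\tau^2-B_\tau\psi_\theta^2-2c\,\psi_\tau\psi_\theta+c_{\tau\theta}\psi^2\big\ra,&
h&:=2c-N+\frac{(2-m)A}\tau,
\end{align*}
and
\begin{equation}\label{defK}
\cK:=\cQ+(qc-N)U+hY+R\,(mU+2Y).
\end{equation}
Then
\begin{equation}\label{balance}
\ddt\int\phi\,(\cD+\cJ)\di r=\int\big(\phi_\tau\cD+\phi_\theta\cJ-\phi\,\cK\big)\di r .
\end{equation}
\end{lemma}

\begin{proof}
Multiply \eqref{eqpsi} by $\psi_\tau$, $\psi_\theta$ and $\psi$ in turn, and integrate over the sphere. Since $r_\tau=1$ and $r_\theta=-1$, we obtain
\begin{align*}
\tfrac12\partial_\theta\la\psi_\tau^2\ra+\partial_\tau(U+Y)+(mU+2Y)/r&=0,\\
\tfrac12\partial_\tau\la\psi_\theta^2\ra+\partial_\theta(U+Y)-(mU+2Y)/r&=0,\\
\partial_\theta\la\psi\psi_\tau\ra-\la\psi_\tau\psi_\theta\ra+qU+2Y&=0 .
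\end{align*}
Add these equations with the coefficients $A$, $B$, $c$, and use
\[
c\,\partial_\theta(\psi\psi_\tau)=\partial_\theta(c\,\psi\psi_\tau)-\tfrac12\partial_\tau(c_\theta\psi^2)+\tfrac12c_{\tau\theta}\psi^2 .
\]
The result is
\[
\partial_\tau\cD+\partial_\theta\cJ+\cQ-(A_\tau+B_\theta)(U+Y)+\frac{A-B}r(mU+2Y)+c\,(qU+2Y)=0 .
\]
As $(A-B)/r=A/\tau+R$, this reads $\partial_t(\cD+\cJ)+\partial_r(\cD-\cJ)+\cK=0$. Integration against $\phi$ gives \eqref{balance}.
\end{proof}

\section{Dynamics of the normal form equation}\label{dynamics}

In \eqref{defK}, the terms containing $Y$ and $R$ come from what was neglected in \eqref{NF}. A monotonicity formula for the normal form is therefore a choice of weights with $\cQ\ge0$ and $N=qc$. We use two choices. They are the one-dimensional multipliers of \cite{WY1}, written in the variables $(s,\theta)$, with $\partial_s=\tau^m\partial_\tau$. We verify their properties, together with the inequality $h\ge0$ needed for the transverse term. In this section $m\le1$, $\tau\ge2$ and $s=s(\tau)$.

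Ahead of the wave we use the Lorentz boost of \eqref{NF}:
\begin{equation}\label{boost}
A=\tau^ms,\qquad B=4-\theta,\qquad c=0 .
\end{equation}
Here $A_\theta=B_\tau=0$ and $A_\tau=1+mA/\tau$. So $\cQ=0$, $N=0$ and $h=(2-m)A/\tau\ge0$.

Behind the front we use a family of weights depending on $\beta\in(0,1)$. Define $\alpha\in(0,1)$ and $a>0$ by
\begin{equation}\label{alpha}
\Big(\frac1\alpha-1\Big)\Big(\frac1\beta-1\Big)=\frac4{q^2},\qquad a:=\frac{1-\alpha}\beta=\frac4{q^2}\cdot\frac\alpha{1-\beta}.
\end{equation}
As $\beta\to0$ we have $\alpha\to1$ and $a\to4/q^2$. For $\theta>0$ put
\begin{equation}\label{weights}
\rho:=s^{\alpha-1}\theta^{\beta-1},\qquad A=\frac{\tau^ms\rho}\alpha,\qquad B=\frac{\theta\rho}\beta,\qquad c=\frac{2\rho}q .
\end{equation}

\begin{lemma}\label{signs}
The weights \eqref{weights} satisfy $N=qc$, $\cQ\ge0$, $c_\theta\le0$ and $0\le h\le2A/\tau$.
\end{lemma}

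\begin{proof}
Since $s'=\tau^{-m}$, we have $A_\tau=\rho+mA/\tau$ and $B_\theta=\rho$. Thus $N=2\rho=qc$. Next,
\[
-A_\theta=\frac{(1-\beta)A}\theta>0,\qquad-B_\tau=\frac{(1-\alpha)B}{\tau^ms}>0,\qquad
A_\theta B_\tau=\frac{(1-\alpha)(1-\beta)}{\alpha\beta}\rho^2=c^2 .
\]
The function $c$ is the product of a positive decreasing function of $\tau$ and a positive decreasing function of $\theta$, so $c_\theta\le0$ and $c_{\tau\theta}\ge0$. Therefore
\[
\cQ=\tfrac12\Big\la\big(|A_\theta|^{1/2}\psi_\tau-|B_\tau|^{1/2}\psi_\theta\big)^2+c_{\tau\theta}\psi^2\Big\ra\ge0 .
\]
Finally, $h=2c-2\rho+(2-m)A/\tau$. The last inequality in \eqref{sprop} gives $(2-m)A/\tau\ge2\rho/\alpha\ge2\rho$, so $h\ge0$. The upper bound follows from $c\le\rho$.
\end{proof}

\section{Approximation results}\label{approx}

We now show that the formulas of Section \ref{dynamics} hold for \eqref{NLW} up to errors which are integrable in time. Throughout, $m\le1$ and $\cE\le C_0$. Implicit constants depend only on $d$, $p$, $C_0$ and the parameters $\beta,b,\kappa$.

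We make two reductions, which remain in force in Appendices \ref{appA} and \ref{appB}. First, it suffices to prove \eqref{cascade} and \eqref{shellest} for compactly supported data. Indeed, let $\chi_0\in C_c^\infty$ be equal to $1$ near the origin. The data $\chi_0(x/n)(u_0,u_1)$ converge to $(u_0,u_1)$ in $H^1\times L^2$, their weighted energies are $O(C_0)$, and at fixed $t$ the left-hand sides of \eqref{cascade} and \eqref{shellest} are continuous functions of the datum. Second, we translate time so that \emph{the datum is given at $t=16$}, and we consider $t\ge16$. Then $\tau\ge t/2$ everywhere, and
\begin{equation}\label{geom}
r\ge t/2,\qquad\tau\simeq r,\qquad0\le4-\theta\le r/2\qquad\text{in the region }\theta\le4 .
\end{equation}
We denote by $\zeta(\theta)$ the continuous function which is $0$ for $\theta\le1$, is $1$ for $\theta\ge2$, and is affine in between.

\subsection{A priori bounds}

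The first proposition controls the region ahead of the wave and the terms of order zero.

\begin{proposition}\label{exterior}
For all $t\ge16$ and $0\le\gamma\le2$,
\begin{align}
\int_{\theta\le4}\big((4-\theta)^2e+u^2\big)\di x&\lesssim1,\label{ext1}\\
\int_{\theta\ge1}\theta^{-\gamma}u^2\di x&\lesssim t^{1-\gamma/2},\label{hardy}\\
\int_{\theta\le2}\tau^ms(\tau)\big(\la\psi_\tau^2\ra+\cW\big)\di r&\lesssim1 .\label{ext2}
\end{align}
Moreover,
\begin{equation}\label{ext3}
\int_{16}^\infty\int_{1\le\theta\le2}\big(\tau^ms(\tau)\la\psi_\tau^2\ra+\cW\big)\di r\di t\lesssim1 .
\end{equation}
\end{proposition}

The proof is in Appendix \ref{appA}. The second proposition says that the solution enters the weakly transverse regime: the incoming, transverse, potential and interior parts of the energy all decay.

\begin{proposition}\label{decay}
Let $\delta:=\min\big(\frac15,\frac{p-1}{p+3}\big)$. For all $t\ge16$,
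\begin{equation}\label{dec}
\int_{\R^d}\Big(u_\tau^2+W+\frac{u^2}{t^2}\Big)\di x+\int_{r\le t/2}e\di x\lesssim t^{-\delta}.
\end{equation}
\end{proposition}

The proof is in Appendix \ref{appB}.

\subsection{The estimate behind the front}

\begin{proposition}\label{key}
Let $0<\beta<\delta$, and let $a$ be given by \eqref{alpha}. For all $t\ge16$,
\begin{equation}\label{keyest}
\int_{2\le\theta\le t/4}\Big(\frac\theta{s(t)^a}\Big)^{\beta}\Big\la\psi_\theta^2+\frac{s(t)}\theta|\psi|^q\Big\ra\di r\lesssim1 .
\end{equation}
\end{proposition}

\begin{proof}
Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1/3]$ and to $1$ on $[1/2,\infty)$. We apply Lemma \ref{identity} with the weights \eqref{weights} and with $\phi=\zeta(\theta)\chi(r/t)$, and we set $I(t):=\int\phi\,(\cD+\cJ)\di r$.

On the support of $\phi$ we have $1\le\theta\le t/3$, $r\simeq\tau\simeq t$ and $\rho\le\theta^{\beta-1}$. Hence \eqref{sprop} and Lemma \ref{signs} give
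\begin{equation}\label{sizes}
\begin{gathered}
A+B\lesssim t\,\theta^{\beta-1}\log t,\qquad B\lesssim\theta^\beta,\qquad c+\theta|c_\theta|\lesssim\theta^{\beta-1},\qquad h\lesssim\theta^{\beta-1}\log t,\\
|R|\lesssim t^{\beta-1}\log t,\qquad\frac{c^2}A\lesssim s(t)^{\alpha-2}s'(t)\,\theta^{\beta-1}\lesssim\frac{\theta^{\beta-1}}t .
\end{gathered}
\end{equation}
In particular $|I(16)|\lesssim1$. The right-hand side of \eqref{balance} has three parts, and we bound each of them from above.

\emph{The term $-\phi\cK$.} By \eqref{defK}, Lemma \ref{signs}, \eqref{UY} and \eqref{sizes},
\[
-\cK\le-hY+|R|\,|mU+2Y|\lesssim\frac{\log t}{t^2}\,\theta^{\beta-1}\la\psi^2\ra+t^{\beta-1}\log t\,\Big(\cW+\frac{\la\psi^2\ra}{t^2}\Big).
\]
We use \eqref{hardy} with $\gamma=1-\beta$ for the first term, and \eqref{dec} for the second. This gives
\[
-\int\phi\,\cK\di r\lesssim\big(t^{(\beta-3)/2}+t^{\beta-\delta-1}\big)\log t,
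\]
which is integrable on $[16,\infty)$ because $\beta<\delta<1$.

\emph{The derivatives of $\chi(r/t)$.} They are $O(1/t)$ and are supported in $t/3\le r\le t/2$, where $\theta\simeq t$. There, by \eqref{dpsi}, \eqref{UY} and \eqref{sizes},
\[
|\cD|+|\cJ|\lesssim t^\beta\log t\;r^{d-1}\big\la e+t^{-2}u^2\big\ra .
\]
By \eqref{dec}, the contribution is $O(t^{\beta-\delta-1}\log t)$, which is again integrable.

\emph{The derivative of $\zeta$.} Since $\partial_\tau\zeta(\theta)=0$, and $\chi(r/t)=1$ for $\theta\le4$, this contribution is $\int_{1\le\theta\le2}\cJ\di r$. In this strip
\[
\cJ\le A\la\psi_\tau^2\ra+B(U+Y)+\frac{c^2}{2A}\la\psi^2\ra
\lesssim\tau^ms(\tau)\la\psi_\tau^2\ra+\cW+\big(t^{-2}+s(t)^{\alpha-2}s'(t)\big)\la\psi^2\ra .
\]
The integral of the right-hand side in $r$ and $t$ is bounded, by \eqref{ext3}, \eqref{ext1} and $\alpha<1$.

We conclude that $I(t)\lesssim1$. To bound $I$ from below, use $c_\theta\le0$, \eqref{UY}, \eqref{sizes} and the inequality $\frac12A\psi_\tau^2+c\,\psi\psi_\tau\ge-c^2\psi^2/(2A)$. They give
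\[
\cD+\cJ\ge\tfrac12B\la\psi_\theta^2\ra+AU-C\,\frac{\log t}t\,\theta^{\beta-1}\la\psi^2\ra .
\]
By \eqref{hardy}, the integral of the last term over $\theta\ge1$ is $O(t^{(\beta-1)/2}\log t)=O(1)$. Thus $\int\phi\,(B\la\psi_\theta^2\ra+AU)\di r\lesssim1$. For $2\le\theta\le t/4$ we have $\phi=1$ and, since $1-\alpha=a\beta$,
\[
B\simeq\Big(\frac\theta{s(t)^a}\Big)^\beta,\qquad AU\simeq\Big(\frac\theta{s(t)^a}\Big)^\beta\frac{s(t)}\theta\la|\psi|^q\ra .
\]
This proves \eqref{keyest}.
\end{proof}

\subsection{The energy spectrum}

\begin{proof}[Proof of Theorem \ref{shell}]
Since $b>4/q^2$, by \eqref{alpha} we can fix $\beta\in(0,\delta)$, depending only on $p$ and $b$, such that $a<b$. Write $s=s(t)$, $\ell:=s^b/3$ and $\eta_0:=\beta(b-a)$. Note that $\eta_0<\min(\delta,2b)$. As $b<1$, we have $2\le\ell\le t/8$ for all $t$ larger than a constant which depends only on $d,p,b$. We claim that for such $t$
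\begin{equation}\label{two}
\int_{|\theta|\ge\ell}e\di x\lesssim s^{-\eta_0},\qquad\int_{|\theta|\le2\ell}u^2\di x\lesssim s^{\,b-2/q}.
\end{equation}

The energy in $\{\theta\le-\ell\}$ is $O(\ell^{-2})$ by \eqref{ext1}. The energy in $\{\theta\ge t/4\}=\{r\le t/2\}$ is $O(t^{-\delta})$ by \eqref{dec}. In the remaining region, \eqref{defW}, \eqref{dpsi}, \eqref{dec} and \eqref{keyest} give
\[
\int_{\ell\le\theta\le t/4}e\di x\lesssim t^{-\delta}+\int_{\ell\le\theta\le t/4}\la\psi_\theta^2\ra\di r\lesssim t^{-\delta}+s^{-\beta(b-a)} .
\]
Since $s\lesssim t$, the first bound in \eqref{two} follows.

For $2\le\theta\le2\ell$, the coefficient of $|\psi|^q$ in \eqref{keyest} is $s^{1-a\beta}\theta^{\beta-1}\gtrsim s^{1-b+\eta_0}\ge s^{1-b}$. For $\theta\le2$ we use \eqref{ext2}, where $\tau^ms(\tau)\cW\ge\tau^ms(\tau)U\gtrsim s\la|\psi|^q\ra$ by \eqref{geom}. Together these give
\[
\int_{|\theta|\le2\ell}\la|\psi|^q\ra\di r\lesssim s^{b-1}.
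\]
By H\"older's inequality in $(r,\omega)$,
\[
\int_{|\theta|\le2\ell}u^2\di x=\int_{|\theta|\le2\ell}\la\psi^2\ra\di r\lesssim\ell^{1-2/q}s^{2(b-1)/q}\lesssim s^{\,b-2/q}.
\]
This proves \eqref{two}.

It remains to return to the original time $t'=t-16$. We have $t'-r=2\theta-16$ and $s(t')/s(t)\to1$. So for large $t$ the set $\{|t'-r|\le s(t')^b\}$ is contained in $\{|\theta|\le2\ell\}$, and its complement is contained in $\{|\theta|\ge\ell\}$. This gives \eqref{shellest} for large times. On a bounded time interval it follows from conservation of energy and from $\|u(t')\|_{L^2}\le\|u_0\|_{L^2}+t'\sqrt{2E}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $\kappa<\kappa_0=1/q-2/q^2$, we can fix $b$ with
\[
4/q^2<b<2/q-2\kappa .
\]
We keep the notation of the previous proof and take $t$ large. Let $\varphi:\R^d\to[0,1]$ be a Lipschitz function with $|\nabla\varphi|\le1$, equal to $1$ for $|\theta|\le\ell$ and to $0$ for $|\theta|\ge2\ell$. On its support $r\ge t/2$, so $|\Div(\varphi\omega)|\lesssim1$. We decompose
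\begin{align*}
\nabla u&=\nabla(\varphi u)-u\nabla\varphi+(1-\varphi)\nabla u,\\
u_t&=-\Div(\varphi u\,\omega)+u\Div(\varphi\omega)-(1-\varphi)u_r+u_\tau .
\end{align*}
The operators $\Pi_M\nabla$ and $\Pi_M\Div$ have norm at most $M$ on $L^2$. For $M=s^\kappa\ge1$, \eqref{two} and \eqref{dec} therefore give
\[
\|\Pi_M\partial u\|_{L^2}^2\lesssim M^2\int_{|\theta|\le2\ell}u^2\di x+\int_{|\theta|\ge\ell}e\di x+\int u_\tau^2\di x\lesssim s^{2\kappa+b-2/q}+s^{-\eta_0}.
\]
Also, $0\le2E-\|\partial u\|_{L^2}^2\le2\int W\di x\lesssim t^{-\delta}$. This proves \eqref{cascade} for large translated times, with $\eta=\min(\eta_0,\,2/q-2\kappa-b)>0$. It holds in the original time $t'$ because $s(t')\le s(t)$. On a bounded time interval it holds because its left-hand side is at most $2E$.

If $E>0$, choose $T$ with $C_1s(T)^{-\eta}\le E$. For $t\ge T$ and $M=s(t)^\kappa$, \eqref{cascade} gives $\|(1-\Pi_M)\partial u\|_{L^2}^2\ge E$. Hence $\|\partial u\|_{\dot H^{\sigma-1}}^2\ge EM^{2(\sigma-1)}$, which is \eqref{growth}.
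\end{proof}

\begin{proof}[Proof of Corollary \ref{noscatt}]
Let $M=s(t)^\kappa$ with $0<\kappa<\kappa_0$. Since $\cM(t)$ commutes with $\Pi_M$,
\[
|(\partial u,\cM(t)g)_{L^2}|\le\|\cM(t)\|\,\big(\|\Pi_M\partial u\|_{L^2}\|g\|_{L^2}+\sqrt{2E}\,\|(1-\Pi_M)g\|_{L^2}\big)\longrightarrow0 .
\]
So $\|\partial u-\cM(t)g\|_{L^2}^2\ge\|\partial u\|_{L^2}^2-o(1)=2E-o(1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{baire}]
The flow is continuous in $H^1\times L^2$. Hence, for fixed $t$, the quantity $\|\partial u(t)\|_{\dot H^{\sigma-1}}\in[0,\infty]$ is a lower semicontinuous function of the datum in $H^\sigma\times H^{\sigma-1}$. It follows that the set $G_n$ of data for which this quantity exceeds $n\,s(t)^{\kappa(\sigma-1)}$ at some $t\ge n$ is open. By \eqref{growth}, applied with an exponent in $(\kappa,\kappa_0)$, the set $\bigcap_{n\ge1}G_n$ contains all nonzero data in $C_c^\infty\times C_c^\infty$, and these are dense.
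\end{proof}

\appendix

\section{Proof of Proposition \ref{exterior}}\label{appA}

\emph{Proof of \eqref{ext1}.} Take $g=(4-\theta)_+^2$ in \eqref{flux}. By \eqref{geom}, $\int g\,e\di x\lesssim1$ at $t=16$. Therefore
\begin{equation}\label{A1}
\sup_{t\ge16}\int(4-\theta)_+^2\,e\di x+\int_{16}^\infty\!\!\int(4-\theta)_+W\di x\di t\lesssim1 .
\end{equation}
Put $y:=2(4-\theta)=r-t+8$. For $y\ge0$ we have $\partial_r(yr^{d-1})\ge r^{d-1}$, and an integration by parts gives $\int_{y\ge0}u^2\di x\le-2\int_{y\ge0}y\,uu_r\di x$. Thus $\int_{y\ge0}u^2\di x\le4\int_{y\ge0}y^2u_r^2\di x\lesssim1$.

\medskip

\emph{Proof of \eqref{hardy}.} By H\"older's inequality it is enough to treat $\gamma=0$ and $\gamma=2$. Since $d(p-1)=2m+p-1\le q$, we have
\[
\int_{r\le t}u^2\di x\lesssim t^{d(p-1)/q}\Big(\int|u|^q\di x\Big)^{2/q}\lesssim t,
\]
which is the case $\gamma=0$. For $\gamma=2$ let $v:=\zeta(\theta)u$. It is supported in $r\le t-2$, and $\|\nabla v\|_{L^2}\lesssim1$ by \eqref{ext1}. With $\Gamma:=t^2-r^2=4\tau\theta$ we have, for $r<t$,
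\[
\Div\frac x\Gamma=\frac{d\,\Gamma+2r^2}{\Gamma^2}\ge\frac{t^2}{\Gamma^2}.
\]
Multiplying by $v^2$ and integrating by parts, we get $\|tv/\Gamma\|_{L^2}\le2\|\nabla v\|_{L^2}$. As $t/\Gamma\ge1/(4\theta)$, this bounds the integral over $\theta\ge2$. The strip $1\le\theta\le2$ is covered by \eqref{ext1}.

\medskip

\emph{Proof of \eqref{ext2} and \eqref{ext3}.} Apply Lemma \ref{identity} with the weights \eqref{boost} and with $\phi=\min(1,(3-\theta)_+/2)$. It gives
\begin{equation}\label{A2}
\ddt\int\phi\,(\cD+\cJ)\di r+\frac12\int_{1\le\theta\le3}\cJ\di r=-\int\phi\,\big(hY+R\,(mU+2Y)\big)\di r .
\end{equation}
For $\theta\le3$ we have $B\ge1$ and $|\theta|\le3(4-\theta)$. By \eqref{sprop} and \eqref{geom},
\[
A+B\lesssim r\log r,\qquad0\le h\lesssim\log r,\qquad|R|\lesssim\frac{(4-\theta)\log r}r\lesssim\min(4-\theta,\ \log r).
\]
By \eqref{UY} and $r\ge t/2$, the right-hand side of \eqref{A2} is therefore at most a constant times
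\[
\int_{\theta\le3}\big((4-\theta)W+t^{-3/2}u^2\big)\di x .
\]
This has a bounded integral over $t\ge16$, by \eqref{A1} and \eqref{ext1}. On the left-hand side of \eqref{A2},
\begin{align*}
\cD+\cJ&=\tfrac12A\la\psi_\tau^2\ra+(A+B)\cW+O\big(\la\psi^2\ra\big)&&\text{for }\theta\le3,\\
\cJ&=\tfrac12A\la\psi_\tau^2\ra+B\,\cW+O\big(t^{-2}\la\psi^2\ra\big)&&\text{for }1\le\theta\le3 .
\end{align*}
By \eqref{ext1}, the first remainder has a bounded integral in $r$, and the second has a bounded integral in $(t,r)$. At $t=16$, the bound $A+B\lesssim r^2$ and \eqref{dpsi} give $\int\phi\,|\cD+\cJ|\di r\lesssim\cE$. We now integrate \eqref{A2} in time. Since $\phi\ge1/2$ for $\theta\le2$, we obtain \eqref{ext2} and \eqref{ext3}. \qed

\section{Proof of Proposition \ref{decay}}\label{appB}

We use the classical dilation identity with a Lorentz invariant weight, which is smooth at $r=0$. For $d=1$ this is a variant of the symmetric case $\alpha=\beta$ of the multipliers in \cite{WY1}. Set
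\[
\nu:=\frac{1-\delta}2=\max\Big(\frac25,\frac2{q+2}\Big),\qquad k:=\frac{d-1}2+\nu,\qquad\Gamma:=t^2-r^2,\qquad w:=\Gamma^{-\nu},
\]
\[
S:=t\partial_t+x\cdot\nabla=\tau\partial_\tau+\theta\partial_\theta,\qquad G:=|\nabla u|^2-u_t^2,\qquad\Lambda:=\frac G2+\frac{|u|^q}q=W-\frac{u_\tau u_\theta}2 .
\]
Multiplying \eqref{NLW} by $Su$ and by $u$, we get
\[
\partial_t(t\Lambda+u_tSu)+\Div(x\Lambda-Su\,\nabla u)+G-(d+1)\Lambda=0,\qquad\tfrac12\Box(u^2)+G+|u|^q=0 .
\]
In the region $r<t$ we add these equations with the coefficients $w$ and $kw$. Since $w_t=-2\nu tw/\Gamma$ and $\nabla w=2\nu xw/\Gamma$, we obtain $\partial_tP_0+\Div P+K=0$, where
\begin{align*}
P_0&=w\,(t\Lambda+u_tSu)+k\big(wuu_t-\tfrac12w_tu^2\big),\\
P&=w\,(x\Lambda-Su\,\nabla u)-k\big(wu\nabla u-\tfrac12u^2\nabla w\big),\\
K&=2\nu w\Big(G+\frac{(Su)^2}\Gamma\Big)+\big(m-2+(q+2)\nu\big)\,w\,\frac{|u|^q}q+\frac k2\,u^2\,\Box w .
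\end{align*}
Consequently
\begin{equation}\label{B1}
\ddt\int\zeta(\theta)P_0\di x=\frac12\int_{1\le\theta\le2}(P_0-\omega\cdot P)\di x-\int\zeta(\theta)K\di x .
\end{equation}

The first two terms of $K$ are nonnegative, because $(q+2)\nu\ge2$ and
\[
G+\frac{(Su)^2}\Gamma=|\nabla_\perp u|^2+\frac{(ru_t+tu_r)^2}\Gamma .
\]
For the third term, $\Box w=2\nu(2\nu+1-d)\Gamma^{-1-\nu}$, and $\Gamma\simeq t\theta$ for $\theta\ge1$. So \eqref{hardy} with $\gamma=1+\nu$ gives
\[
-\int\zeta K\di x\lesssim t^{-1-\nu}\,t^{(1-\nu)/2}=t^{-1-(3\nu-1)/2}.
\]
This is integrable in time, since $\nu>1/3$.

In the strip $1\le\theta\le2$,
\[
P_0-\omega\cdot P=w\Big(\tau u_\tau^2+2\theta W+k\,uu_\tau+\frac{k\nu}{2\tau}u^2\Big)\lesssim t^{-\nu}\Big(\tau\,r^{1-d}\psi_\tau^2+W+\frac{u^2}t\Big),
\]
where we used \eqref{dpsi}. The space-time integral of the right-hand side over the strip is bounded, by \eqref{ext3}, \eqref{ext1} and $\tau\le\tau^ms(\tau)$. Since $\int\zeta|P_0|\di x\lesssim1$ at $t=16$, it follows from \eqref{B1} that $\int\zeta P_0\di x\lesssim1$ for all $t\ge16$.

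The terms of $P_0$ which contain $k$ have bounded integrals. Indeed, $|w_t|\lesssim w/\theta$, and \eqref{hardy} with $\gamma=2\nu$ and with $\gamma=1+\nu$ gives
\[
\int_{\theta\ge1}w|uu_t|\di x\lesssim\Big(\int_{\theta\ge1}w^2u^2\di x\Big)^{1/2}\lesssim t^{(1-3\nu)/2},\qquad
\int_{\theta\ge1}|w_t|u^2\di x\lesssim t^{(1-3\nu)/2}.
\]
The remaining part of $P_0$ is $w$ times
\[
t\Lambda+u_tSu=\tfrac12\tau u_\tau^2+\tfrac12\theta u_\theta^2+tW\ge0 .
\]
Since $w\ge t^{-2\nu}$, we conclude that
\[
\int_{\theta\ge2}\Big(u_\tau^2+\frac\theta t\,u_\theta^2+W\Big)\di x\lesssim t^{2\nu-1}=t^{-\delta}.
\]
This controls the energy in $\{r\le t/2\}$, where $\theta\ge t/4$. For $\theta\le2$, \eqref{ext2}, \eqref{ext1} and \eqref{dpsi} give $\int_{\theta\le2}(u_\tau^2+W)\di x\lesssim t^{-1}$. Finally, $\int u^2\di x\lesssim t$ by \eqref{ext1} and \eqref{hardy}. This proves \eqref{dec}. \qed

\section{Proof of Proposition \ref{sharp}}\label{appC}

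Here the datum is given at $t=0$, and constants may depend on $(u_0,u_1)$ but not on $\epsilon\in(0,1]$. We use the standard device of testing the solution against a free wave.

By density, there is a real solution $z$ of $\Box z=0$, whose data have Fourier transforms in $C_c^\infty(\R^d\setminus\{0\})$, such that $\int(u_1z_t+\nabla u_0\cdot\nabla z)\di x=1$ at $t=0$. Fix $M$ with $\Pi_Mz=z$. The method of stationary phase gives, for every $n$ and all $t\ge0$,
\[
|z_t(t,x)|\le C_n(1+t)^{-(d-1)/2}(1+|\theta|)^{-n}.
\]
Since $q(d-1)/2-(d-1)=m>1$, it follows that
\[
\int_0^\infty\!\!\int(1+\theta^2)^p|z_t|^q\di x\di t\lesssim\int_0^\infty(1+t)^{-m}\di t<\infty .
\]
On the other hand, \eqref{flux} with $g=\pi/2-\arctan\theta$ gives
\[
\int_0^\infty\!\!\int\frac{|u|^q}{1+\theta^2}\di x\di t\lesssim E\lesssim\epsilon^2 .
\]
By H\"older's inequality, $\int_0^\infty\!\int|u|^p|z_t|\di x\di t\lesssim\epsilon^{2p/q}$. Now $\ddt\int\partial u\cdot\partial z\di x=-\int|u|^{p-1}u\,z_t\di x$, and $\|\partial z(t)\|_{L^2}$ is constant. Hence for all $t\ge0$
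\[
\|\Pi_M\partial u(t)\|_{L^2}\,\|\partial z(0)\|_{L^2}\ge\int\partial u\cdot\partial z\di x\ge\epsilon-C\epsilon^{2p/q}.
\]
As $2p/q>1$, the right-hand side is at least $\epsilon/2$ for small $\epsilon$. \qed

\end{document}
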